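\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\supp}{supp}
\newcommand{\nbhd}{\mathcal{N}}
\newcommand{\ceq}{\stackrel{c}{=}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{Residual finiteness of RAAGedy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
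Let $\Delta$ be a finite graph with no induced square and no two vertices with the same star. We show that every finitely generated group quasiisometric to the right-angled Artin group $A_\Delta$ is residually finite and virtually torsion-free. There is no hypothesis on the dimension of $A_\Delta$ or on its outer automorphism group.

In the converse direction, an induced square always yields a quasiisometric group that is not residually finite. For an arbitrary square-free graph we determine exactly which groups in the quasiisometry class are residually finite: the only obstruction is the one that occurs in the examples of Leary and Minasyan.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our aim is to understand how much of the algebra of a right-angled Artin group (RAAG) is determined by its large scale geometry. Cashen, Dani, Edletzberger, and Karrer \cite{CDEK} call a right-angled Coxeter group \emph{RAAGedy} if it is quasiisometric to a RAAG. They construct many such quasiisometries, and ask whether the groups involved are also related algebraically. We apply their adjective to all finitely generated groups.

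In this generality one cannot expect a quasiisometry to imply commensurability. The RAAGs defined by trees of diameter at least three form one quasiisometry class \cite{BN08}, but infinitely many commensurability classes \cite{CKZ19}. A more basic problem is whether a RAAGedy group has a good supply of finite-index subgroups at all.

\begin{question}\label{q:main}
Which RAAGedy groups are residually finite?
\end{question}

Two kinds of counterexample are known. Wise \cite{Wis07} and Burger and Mozes \cite{BM00} found groups quasiisometric to $F_2\times F_2$ that are not residually finite. Leary and Minasyan \cite{LM21} found such groups quasiisometric to $\ZZ^2\times F_2$; these contain an element that commensurates a copy of $\ZZ^2$ and rotates it through an irrational angle. We show that a RAAGedy group is residually finite as soon as these two phenomena are excluded.

\subsection{Background}\label{sec:background}
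The main positive results on Question~\ref{q:main} concern two opposite kinds of presentation graph $\Delta$.

If $\Delta$ is a tree then $A_\Delta$ is a 3--manifold group. Up to finite kernels and finite index, the question is then settled by the rigidity theorem of Kapovich and Leeb \cite{KL97} and the residual finiteness theorem of Hempel \cite{Hem87}.

If $\mathrm{Out}(A_\Delta)$ is finite then Huang and Kleiner \cite{HK18} prove that every group quasiisometric to $A_\Delta$ acts geometrically on a CAT(0) cube complex. Huang \cite{Hua18} proves that such a group is commensurable to $A_\Delta$ if, in addition, $\Delta$ has no induced square and no nontrivial automorphism of $\Delta$ fixes the star of a vertex pointwise. He also shows that induced squares must be excluded.

\subsection{Summary of the main results}\label{sec:summary}
A graph is \emph{square-free} if it has no induced 4--cycle. The graph $\Delta$ is square-free if and only if $A_\Delta$ does not contain $F_2\times F_2$ \cite{Kam09}.

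\begin{theorem}\label{thm:graphs}
Let $\Delta$ be a finite graph satisfying:
\begin{itemize}
\item[$(*)$] If two distinct vertices have the same star, then that star is a clique.
\end{itemize}
Then every finitely generated group quasiisometric to $A_\Delta$ is residually finite if and only if $\Delta$ is square-free.
\end{theorem}

Every triangle-free graph satisfies $(*)$, so this covers all 2--dimensional RAAGs. The graph of $\ZZ^2\times F_2$ is square-free and violates $(*)$, so the condition cannot simply be dropped. Without it, we still get an exact criterion for each individual group.

\begin{theorem}\label{thm:groups}
Let $\Delta$ be any finite square-free graph, and let $G$ be a finitely generated group quasiisometric to $A_\Delta$. The following are equivalent:
\begin{enumerate}
\item $G$ is residually finite.\label{item:rf}
\item Every finite subset of $G$ injects into a quotient of $G$ that is hyperbolic and acts geometrically on a CAT(0) cube complex.\label{item:rh}
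\item Whenever $g\in G$ commensurates a finitely generated Abelian subgroup, some positive power of $g$ centralizes a finite-index subgroup of it.\label{item:nolm}
\end{enumerate}
\end{theorem}

Condition~\eqref{item:nolm} holds in every biautomatic group \cite{Val21}, and so in every cocompactly cubulated group \cite{NR98}. Such a group is therefore residually finite if it is quasiisometric to a square-free RAAG. The proof also describes a finite-index subgroup.

\begin{corollary}\label{cor:special}
If $G$ satisfies the conditions of Theorem~\ref{thm:groups}, then it has a torsion-free finite-index subgroup that acts on a CAT(0) cube complex with free Abelian cube stabilizers and with quotient a compact special cube complex.
\end{corollary}

The proof has three steps.
\begin{enumerate}[(I)]
\item In Section~\ref{sec:complex} we make $G$ act cocompactly on a hyperbolic CAT(0) cube complex $Y$ whose cube stabilizers correspond to standard flats of $A_\Delta$.
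\item In Section~\ref{sec:centers} we use \eqref{item:nolm} or $(*)$ to choose coordinates on all of these stabilizers at once, $G$--equivariantly. They substitute for the conjugates of the standard generators of $A_\Delta$.
\item In Section~\ref{sec:positive} we kill the $n$--th powers of the coordinates. For large $n$ the quotient is hyperbolic and cocompactly cubulated, so Agol's theorem \cite{Ago13} applies.
\end{enumerate}
The converse implications are proved in Section~\ref{sec:negative}.

\subsection{Comparison to earlier methods}
The arguments of \cite{HK18,Hua18} start from the fact that, when $\mathrm{Out}(A_\Delta)$ is finite, quasiisometries act on the right-angled building of $A_\Delta$. In general they do not, and even automorphisms need not preserve standard lines. We use only the subcomplexes that Huang \cite{Hua17} showed to be preserved for every $\Delta$. We cut $G$ along them, and keep those complementary components whose frontiers are coarsely standard. Our conclusion is weaker than commensurability, as the tree RAAGs show it must be.

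The passage from walls to a cube complex is Sageev's \cite{Sag95}, and the use of the Helly property to prove cocompactness is also standard; see \cite{HrW14}. Choosing compatible finite-index subgroups of cell stabilizers goes back to Hempel \cite{Hem87}. Dehn fillings that keep the quotient of a cube complex CAT(0) were studied by Groves and Manning \cite{GM23} for hyperbolic and relatively hyperbolic groups. Mangioni and Sisto \cite{MS} obtain hyperbolic quotients of certain hierarchically hyperbolic groups by killing powers of central directions. Our groups are usually not relatively hyperbolic, and we prove what we need about fillings directly.

\section{Preliminaries}\label{sec:prelim}
If $\Delta$ is a clique then every group quasiisometric to $A_\Delta$ is virtually Abelian, and all of the results above are clear. From now on $\Delta$ is a finite simple graph that is not a clique.

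\subsection{Graphs}
We identify induced subgraphs with their vertex sets. For $T\subset\Delta$ put $T^\perp:=\bigcap_{t\in T}\lk(t)$, with $\emptyset^\perp=\Delta$. As in \cite{CDEK}, a vertex $v$ is a \emph{satellite} if $\lk(v)\subset\lk(w)$ for some $w\neq v$. Otherwise we call $v$ \emph{axial}. Define:
\[\zeta(v):=\{w\mid \st(v)\subset\st(w)\}\]
This clique generates the center of $A_{\st(v)}$. A set $T$ is \emph{closed} if $\zeta(v)\subset T$ for all $v\in T$.

If $v$ is axial then $\lk(v)^\perp=\{v\}$ and $\zeta(v)=\{w\mid\lk(v)\subset\st(w)\}$. If $v$ is a satellite then $\lk(v)^\perp$ has at least two vertices, and $v$ is isolated in it.

\begin{lemma}\label{lem:joins}
Suppose $\Delta$ is square-free and every vertex of $S$ is adjacent to every vertex of $T$. Then one of $S$ and $T$ is a (possibly empty) clique of axial vertices.
\end{lemma}
\begin{proof}
If $u$ is a satellite of $u'$ then $u$ and $u'$ are not adjacent, so $\lk(u)$ is a clique. Each vertex of $\lk(u)$ has both $u$ and $u'$ in its link, so by the previous sentence it is axial. Now one of $S$ and $T$ is a clique, say $S$. Either $S$ consists of axial vertices, or it contains a satellite $u$, and then $T\subset\lk(u)$.
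\end{proof}

\subsection{Coarse geometry of standard subcomplexes}
Let $\Sigma=\Sigma_\Delta$ be the universal cover of the Salvetti complex. Its vertex set is $A_\Delta$ with the word metric, and we identify subcomplexes with their vertex sets. The \emph{components} of a set of vertices in a graph are those of the induced subgraph. We write $\nbhd_r$ for the closed $r$--neighborhood. Two sets are \emph{$D$--close} if their Hausdorff distance is at most $D$, and \emph{coarsely equivalent}, written $\ceq$, if this holds for some $D$.

A \emph{standard subcomplex of type $T$} is a translate $B=g\Sigma_T$. It is a \emph{standard flat} if $T$ is a clique, and a \emph{standard line} if $|T|=1$. Its \emph{parallel copies} are the $gh\Sigma_T$ for $h\in A_{T^\perp}$. With the Hausdorff metric they form a copy of $\Sigma_{T^\perp}$, and their union is the \emph{parallel set} $\Par(B):=g\Sigma_{T\cup T^\perp}$.

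We use the following facts freely; see \cite[Section~2]{CDEK} and \cite{HW08}.
\begin{enumerate}[(C1)]
\item Finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property). A convex subcomplex $Z$ has a 1--Lipschitz gate projection $\pi_Z$, and the hyperplanes separating $x$ from $\pi_Z(x)$ are those separating $x$ from $Z$. The convex hull of $\nbhd_r(Z)$ lies in $\nbhd_{r\dim\Sigma}(Z)$.
\item If $Z$ and $Z'$ are convex then $\pi_Z(Z')$ and $\pi_{Z'}(Z)$ are parallel convex subcomplexes at distance $d(Z,Z')$, crossed by exactly the hyperplanes that cross both $Z$ and $Z'$. Moreover, $\nbhd_r(Z)\cap\nbhd_r(Z')\subset\nbhd_{2r}(\pi_Z(Z'))$.
\item If $B$ and $B'$ are standard of types $T$ and $T'$ then $\pi_B(B')$ is standard of type $T\cap T'\cap U^\perp$, where $U$ is the set of labels on a shortest path from $B$ to $B'$. Consequently, $B$ lies in a bounded neighborhood of $B'$ if and only if $B'$ contains a parallel copy of $B$.
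\end{enumerate}

If $H$ and $H'$ are subgroups of a finitely generated group, then $\nbhd_r(H)\cap\nbhd_r(H')$ lies in a bounded neighborhood of $H\cap H'$ \cite[Lemma~2.2]{MSW11}. In particular, coarsely equivalent subgroups are commensurable. A subgroup that, in the induced metric, is quasiisometric to a geodesic space is finitely generated and undistorted. A group quasiisometric to $\ZZ^k$ is virtually $\ZZ^k$, and a quasiisometric embedding $\RR^k\to\RR^k$ is coarsely surjective, with a constant depending only on $k$ and the embedding constants \cite{DK18}.

\subsection{Compliant subcomplexes}
\begin{definition}
A set $T\subset\Delta$, or a standard subcomplex of type $T$, is \emph{compliant} if for all $L$ and $A$ there is $D$ such that every $(L,A)$--quasiisometry $\Sigma\to\Sigma$ takes every standard subcomplex of type $T$ $D$--close to a standard subcomplex.
\end{definition}
This is the broader meaning of the word that is suggested in \cite[Section~7]{CDEK}. Huang's term is `stable'. We need two published results.

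\begin{theorem}[Huang {\cite[Section~3]{Hua17}}]\label{thm:huang}
For every vertex $v$ of a finite graph $\Delta$, the set $\{w\mid\lk(v)\subset\st(w)\}$ is compliant.
\end{theorem}

\begin{theorem}[Kapovich, Kleiner, and Leeb {\cite{KKL98}}; see {\cite[Section~2]{Hua17}}]\label{thm:kkl}
Use the maximal join decompositions of $T$ and $T'$ to write each of $\Sigma_T$ and $\Sigma_{T'}$ as the product of a Euclidean factor and some irreducible non-Euclidean factors. Up to a permutation, a quasiisometry $\Sigma_T\to\Sigma_{T'}$ induces quasiisometries between the non-Euclidean factors that coarsely commute with the projections. All constants depend only on the graphs and the quasiisometry constants.
\end{theorem}

\begin{lemma}\label{lem:compliant}\leavevmode
\begin{enumerate}
\item Suppose $B$ is compliant of type $T$, $f$ is a quasiisometry of $\Sigma$, and $f(B)\ceq B'$ with $B'$ standard of type $T'$. Then $B'$ is compliant, $f(\Par(B))$ is close to $\Par(B')$, and $f$ induces a quasiisometry $\Sigma_{T^\perp}\to\Sigma_{T'^\perp}$, with constants depending only on those of $f$. In particular, $T\cup T^\perp$ is compliant.\label{item:par}
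\item The projection of one compliant subcomplex to another is compliant.
\item Compliant sets are closed.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) To control the image of a translate $gB'$ under a quasiisometry $f'$, apply compliance of $B$ to $f'\circ g\circ f$. Thus $B'$ is compliant. Now $f$ takes each parallel copy of $B$ close to a parallel copy of $B'$, and a coarse inverse of $f$ does the reverse. The remaining claims follow.

(2) By (C2), a quasiisometry takes $\pi_B(B')$ close to the projection between the standard subcomplexes that approximate the images of $B$ and $B'$. The bound depends only on the quasiisometry constants and $d(B,B')$, so it holds for all translates of the pair.

(3) Suppose $v\in T$ and $w\in\zeta(v)-T$. The automorphism $v\mapsto vw$ takes $A_T$ to a subgroup whose span in $H_1(A_\Delta;\QQ)$ is not a coordinate subspace. This subgroup is not commensurable to a conjugate of any $A_{T'}$, so it is not coarsely equivalent to a standard subcomplex.
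\end{proof}

\begin{definition}
A \emph{separator} is a standard subcomplex of type $\st(v)$ with $v$ axial, or of type $\lk(v)$ with $v$ a satellite.

A compliant set $T$, or a standard subcomplex of that type, is \emph{admissible} if $T'^\perp\subset T$ whenever $T'\subset T$ is compliant and $T'^\perp$ is a single vertex.
\end{definition}

For example, in the path with consecutive vertices $a,b,c,d$, the separators have types $\{a,b,c\}$, $\{b,c,d\}$, $\{b\}$, and $\{c\}$.

\begin{lemma}\label{lem:separators}
Separators are admissible, and every quasiisometry of $\Sigma$ takes admissible subcomplexes close to admissible subcomplexes. If $v$ is axial then $\zeta(v)$ is compliant.
\end{lemma}
\begin{proof}
Let $T$ be the set in Theorem~\ref{thm:huang}. Then $T\cup T^\perp=\lk(v)\cup\lk(v)^\perp$ is compliant. If $v$ is axial, these two sets are $\zeta(v)$ and $\st(v)$. If $v$ is a satellite then $\Sigma_{\lk(v)^\perp}$ is an irreducible non-Euclidean factor of $\Sigma_{T\cup T^\perp}$. The fibers of the projection to this factor have type $\lk(v)$, so $\lk(v)$ is compliant by Theorem~\ref{thm:kkl}.

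Suppose $T'\subset\st(v)$ and $|T'^\perp|=1$. If $v\in T'$ then $T'^\perp\subset\lk(v)$, and otherwise $T'^\perp=\{v\}$. If $v$ is a satellite and $T'\subset\lk(v)$ then $|T'^\perp|\geq 2$. Thus separators are admissible.

Finally, a compliant $P$ is admissible if and only if, whenever a compliant $B$ lies in a bounded neighborhood of $P$ and its parallel copies form a quasiline, $\Par(B)$ also lies in a bounded neighborhood of $P$. By Lemma~\ref{lem:compliant}\eqref{item:par}, quasiisometries preserve this property.
\end{proof}

The point of admissibility is that such a subcomplex cannot cut an axial line in half:

\begin{lemma}\label{lem:detour}
Let $P$ be admissible and let $\ell$ be a standard line of axial type. If $\pi_\ell(P)$ is a point, then $\ell$ lies in a 2--dimensional standard flat $F$ such that $\pi_F(P)$ is a point.
\end{lemma}
\begin{proof}
Let $v$ be the type of $\ell$. The projection $B$ of $P$ to $\Par(\ell)$ is compliant, and its type $T'$ is contained in $\lk(v)$. Suppose $T'=\lk(v)$. Then $T'^\perp=\{v\}$ and $\Par(B)=\Par(\ell)$. Since $P$ contains a parallel copy of $B$, admissibility gives $\Par(\ell)\subset P$, a contradiction. Hence there is $x\in\lk(v)-T'$, and we take $F$ of type $\{v,x\}$.
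\end{proof}

\subsection{Complementary components}
If $E$ is a set of vertices in a graph, let $\partial E$ be the set of vertices of $E$ that have a neighbor outside $E$.

\begin{lemma}\label{lem:components}
Let $P$ be a standard subcomplex of closed type, and let $E$ be a component of $\Sigma-\nbhd_\rho(P)$. Then $\pi_P(E)$ is a standard subcomplex of closed type, and is $(\rho+1)$--close to $\partial E$.
\end{lemma}
\begin{proof}
We may assume that $P=\Sigma_T$ and that $E$ meets $\Omega:=\pi_P^{-1}(1)$. Every vertex is uniquely $af$ with $a\in A_T$ and $f\in\Omega$, and its distance to $P$ is $|f|$. An edge whose endpoints have different projections is dual to a hyperplane crossing $P$. Such edges are exactly those from $af$ to $at^{\pm1}f$, with $t\in T$ and $f\in\Omega\cap A_{\lk(t)}$.

Let $\Omega_0$ be a component of $E\cap\Omega$, and let $T_0$ be the set of $t\in T$ such that $\Omega_0$ meets $A_{\lk(t)}$. The description of the edges gives $E=A_{T_0}\Omega_0$, so $\pi_P(E)=\Sigma_{T_0}$. A geodesic from a vertex of $E$ to its projection passes through $\partial E$, which gives the distance bound.

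Let $v\in T_0$, $w\in\zeta(v)$, and $f\in\Omega_0\cap A_{\lk(v)}$. Then $w\in T$ and $f\in\langle w\rangle\times A_{\lk(w)}$. Since $\pi_P(f)=1$, we have $f\in A_{\lk(w)}$. Thus $w\in T_0$.
\end{proof}

\section{A hyperbolic cube complex}\label{sec:complex}
Until the end of Section~\ref{sec:lm}, $\Delta$ is square-free and $G$ is a finitely generated group with coarse inverse quasiisometries $\phi\colon G\to\Sigma$ and $\psi\colon\Sigma\to G$, where $\phi(1)=1$. The formula $g\cdot x:=\phi(g\psi(x))$ defines a quasiaction of $G$ on $\Sigma$. A bound is \emph{uniform} if it depends only on these data and on choices already fixed, and not on the element, coset, wall, or cube under discussion.

A \emph{grid of size $m$} in a cube complex is a cubical map of $[0,m]^2$ that is an isometric embedding of 1--skeleta.

\begin{proposition}\label{prop:complex}
$G$ acts cocompactly on a CAT(0) cube complex $Y$. For each cube $\sigma$, with stabilizer $G_\sigma$, there are a convex subcomplex $Z_\sigma\subset\Sigma$ and a standard flat $F_\sigma\subset Z_\sigma$ such that:
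\begin{enumerate}[(a)]
\item If $\tau$ is a face of $\sigma$ then $Z_\sigma\subset Z_\tau$.\label{item:nested}
\item For each $\sigma$, the Hausdorff distance between $\phi(gG_\sigma)$ and $Z_{g\sigma}$ is bounded independently of $g\in G$.\label{item:orbit}
\item $Z_\sigma$ is uniformly close to $F_\sigma$, and the type of $F_\sigma$ is a closed set of axial vertices.\label{item:flat}
\end{enumerate}
Moreover, there is $m_0$ such that $Y$ contains no grid of size $m_0$.
\end{proposition}

The proof occupies this section. Square-freeness is used only for the last sentence.

\subsection{Separators are close to cosets}
\begin{lemma}\label{lem:stabilizer}
If $B$ is compliant then the subgroup $G_B:=\{g\mid g\cdot B\ceq B\}$ satisfies $\phi(G_B)\ceq\Par(B)$. In particular, it is finitely generated.
\end{lemma}
\begin{proof}
If $g\in G_B$ then $g\cdot B$ is uniformly close to a parallel copy of $B$, so $\phi(g)$ is at bounded distance from $\Par(B)$. Conversely, suppose $\phi(g)$ is within a fixed distance of a parallel copy $B'$ of $B$. Then $g^{-1}\cdot B'$ is uniformly close to a standard subcomplex that meets a fixed ball about $1$. There are finitely many of these, so $g^{-1}\cdot B$ belongs to one of finitely many coarse equivalence classes. Hence $g$ belongs to one of finitely many cosets $G_Bg_i$.
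\end{proof}

\begin{lemma}\label{lem:cosets}
There are a constant $D$ and finitely many subgroups of $G$ whose left cosets form a family $\mathcal K$ with the following properties. For every $K\in\mathcal K$, the set $\phi(K)$ is $D$--close to an admissible subcomplex. Every separator is $D$--close to $\phi(K)$ for some $K\in\mathcal K$.
\end{lemma}
\begin{proof}
We first show that each separator $B$ is coarsely equivalent to $\phi(H)$ for some subgroup $H$. If $B$ has type $\st(v)$ then $\Par(B)=B$, so take $H=G_B$.

Suppose $B$ has type $\lk(v)$ with $v$ a satellite. The group $G_B$ quasiacts on the space $X=\Sigma_{\lk(v)^\perp}$ of parallel copies of $B$, which has infinitely many ends. Let $x_0\in X$ correspond to $B$. For $g\in G_B$, the distances $d(\phi(g),B)$ and $d(g\cdot x_0,x_0)$ differ by a bounded amount.

Consider ordered partitions of the ends of $X$ into three nonempty parts. Say that a ball \emph{determines} such a partition if the ends of each of its complementary components lie in a single part. A ball determines only finitely many partitions. Two disjoint balls cannot determine the same one: each ball has a complementary component containing the other ball, and these two components cover $X$, so there would be at most two parts.

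Fix a partition $\mathcal O$ determined by a ball about $x_0$, and let $H$ be its stabilizer in $G_B$. There is $s$ such that the $s$--ball about $g\cdot x_0$ determines $g\mathcal O$ for all $g\in G_B$. Therefore $H\cdot x_0$ is bounded. Conversely, if $g\cdot x_0$ is within a fixed distance of $x_0$, then there are only finitely many possibilities for $g^{-1}\mathcal O$, so $g$ belongs to one of finitely many cosets $Hg_i$. Together with Lemma~\ref{lem:stabilizer}, this gives $\phi(H)\ceq B$.

For each separator $P$ choose $g_P\in\psi(P)$. Then $g_P^{-1}\cdot P$ is uniformly close to one of finitely many standard subcomplexes. If $P$ and $P'$ give the same one, then $P$ is uniformly close to $g_Pg_{P'}^{-1}\cdot P'$. Thus every separator is uniformly close to a $G$--translate of one of finitely many separators. Take the corresponding subgroups $H$ and apply Lemma~\ref{lem:separators}.
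\end{proof}

\subsection{Walls}\label{sec:walls}
We would like to use the components of $G-\nbhd_r(K)$ as halfspaces. The generators of $G$ might join components of the corresponding subset of $\Sigma$ in a way that destroys convexity. To avoid this we compare several radii.

Let $p:=2|\Delta|+3$. Given radii $r_0<\dots<r_p$ and $\rho_0<\dots<\rho_{p-1}$, a coset $K\in\mathcal K$, and an admissible $P$ that is $D$--close to $\phi(K)$, write:
\begin{itemize}
\item $C_i(g)$ for the component of $G-\nbhd_{r_i}(K)$ containing $g$.
\item $E_i(g)$ for the component of $\Sigma-\nbhd_{\rho_i}(P)$ containing $\phi(g)$.
\end{itemize}
A quasiisometry takes a path far from a set close to a path far from the image of the set. We can therefore choose $r_0,\rho_0,r_1,\rho_1,\dots$ successively, independently of $K$ and $P$, so that each $\phi(C_0(g))$ lies in one component of $\Sigma-P$, and so that whenever $d(g,K)>r_{i+1}$:
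\[\phi(C_{i+1}(g))\subset E_i(g)\qquad\text{and}\qquad\psi(E_i(g))\subset C_i(g)\]
A vertex of $C_i(g)$ is at least as near to $\partial C_i(g)$ as it is to $K$, and similarly for $E_i(g)$. Hence there is a uniform $D'$ with:
\begin{equation}\label{eq:sandwich}
\phi(\partial C_{i+1}(g))\subset\nbhd_{D'}(\partial E_i(g))\qquad\text{and}\qquad\partial E_i(g)\subset\nbhd_{D'}(\phi(\partial C_i(g)))
\end{equation}

\begin{definition}
A subset of $G$ is a \emph{good component} if it equals $C_i(g)$ for some $K\in\mathcal K$, $i<p$, and $g$ such that $d(g,K)>r_{i+1}$ and $\partial C_i(g)\ceq\partial C_{i+1}(g)$. A \emph{wall} is a partition $\{C,G-C\}$ with $C$ a good component. Its two parts are \emph{halfspaces}.
\end{definition}

Only finitely many $K\in\mathcal K$ meet a given ball. It follows that the triples $(K,i,C_{i+1}(g))$ fall into finitely many $G$--orbits, and that each edge of the Cayley graph is cut by a uniformly bounded number of walls. In particular, the Hausdorff distance in the definition of a good component is uniformly bounded. By \eqref{eq:sandwich} and Lemma~\ref{lem:components}, for every good component $C$ the set $\phi(\partial C)$ is uniformly close to a standard subcomplex $B$ of closed type.

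Choose such a $B$ for each wall, and let $\hat B$ be the convex hull of $\nbhd_s(B)$. Take the uniform constant $s$ so large that the wall does not separate $\psi(x)$ from $\psi(x')$ when $x$ and $x'$ are adjacent vertices outside $\hat B$, and does not separate $g$ from $\psi\phi(g)$ when $\phi(g)\notin\hat B$. For each halfspace $\hs$ of the wall define:
\[\hs^+:=\hat B\cup\psi^{-1}(\hs)\]
This is the union of the convex set $\hat B$ with some of its complementary components, so it is convex. We have $\phi(\hs)\subset\hs^+$ and $\psi(\hs^+)\subset\nbhd_{D_1}(\hs)$ for a uniform $D_1$.

\begin{lemma}\label{lem:enough}
There is a uniform $R$ with the following property. Let $P$ be a separator, let $E$ be a component of $\Sigma-P$, and let $x\in E$ satisfy $d(x,P)>R$. Then there is a halfspace $\hs$ with $x\notin(G-\hs)^+$ and $\hs^+\subset\nbhd_R(E)$.
\end{lemma}
\begin{proof}
Take $K$ with $\phi(K)$ $D$--close to $P$, and put $g:=\psi(x)$. If $R$ is large then $d(g,K)>r_p$ and $\phi(g)\in E$. The $p$ standard subcomplexes $\pi_P(E_i(g))$ form a decreasing sequence, so they take at most $|\Delta|+1$ values. Some three consecutive ones coincide, say those with indices $i$, $i+1$, and $i+2$. By \eqref{eq:sandwich} and Lemma~\ref{lem:components}, the sets $\phi(\partial C_{i+1}(g))$ and $\phi(\partial C_{i+2}(g))$ are both coarsely equivalent to this common subcomplex. So $\hs:=C_{i+1}(g)$ is a good component.

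We have $\phi(\hs)\subset E$, and $\hs^+$ lies in a uniform neighborhood of $\phi(\hs)$. The set $\hat B$ for this wall lies in a uniform neighborhood of $P$, so it does not contain $x$ if $R$ is large. Since $\psi(x)\in\hs$, the lemma follows.
\end{proof}

\subsection{The dual complex}
Let $Y$ be the CAT(0) cube complex dual to the walls \cite{Sag95,HrW14}. A vertex of $Y$ is a choice of one halfspace from each wall, such that the chosen halfspaces pairwise intersect and each element of $G$ lies in all but finitely many of them. For a cube $\sigma$, let $\mathcal H(\sigma)$ be the set of halfspaces chosen by at least one vertex of $\sigma$. Define:
\[Z_\sigma:=\bigcap_{\hs\in\mathcal H(\sigma)}\hs^+\qquad\qquad R_\sigma:=\bigcap_{\hs\in\mathcal H(\sigma)}\nbhd_{D_1}(\hs)\]
Item~\ref{item:nested} of Proposition~\ref{prop:complex} is immediate. Also, $gR_\sigma=R_{g\sigma}$ and $\psi(Z_\sigma)\subset R_\sigma$.

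\begin{lemma}\label{lem:cocompact}
$Z_\sigma$ is nonempty and uniformly close to $\phi(R_\sigma)$. The action of $G$ on $Y$ is cocompact, and Item~\ref{item:orbit} holds.
\end{lemma}
\begin{proof}
Two members of $\mathcal H(\sigma)$ either intersect or are complementary, so the convex sets $\hs^+$ pairwise intersect. Let $x\in\Sigma$. Only finitely many of these sets omit $x$, and their intersection $Z'$ is nonempty by the Helly property. Each of the others contains $x$ and meets $Z'$, so it contains $\pi_{Z'}(x)$. Thus $\pi_{Z'}(x)\in Z_\sigma$.

By the Helly property again, every hyperplane separating $x$ from $Z'$ separates $x$ from some $\hs^+$. If $x\in\phi(R_\sigma)$, all of these hyperplanes pass uniformly near $x$. Their number, and hence $d(x,Z_\sigma)$, is then uniformly bounded. This proves the first statement.

If $1\in R_\tau$ then every vertex of $\tau$ chooses the halfspace containing $1$, except possibly for the finitely many walls that cut the $D_1$--ball about $1$. So there are only finitely many such cubes $\tau$. Every $g\in R_\sigma$ satisfies $1\in R_{g^{-1}\sigma}$. It follows that there are finitely many orbits of cubes, and that $R_\sigma$ is a finite union of cosets $G_\sigma g$. This gives Item~\ref{item:orbit}.
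\end{proof}

An \emph{axis} is a parallelism class of standard lines of axial type. We use a representative line $\ell$ in the notation. Neither $\Par(\ell)$ nor the set of hyperplanes crossing $\ell$ depends on the representative.

\begin{lemma}
There are standard flats $F_\sigma\subset Z_\sigma$ satisfying Item~\ref{item:flat}.
\end{lemma}
\begin{proof}
Write $Z=Z_\sigma$. If $x\in Z$ is as in Lemma~\ref{lem:enough} then $G-\hs\notin\mathcal H(\sigma)$, so $\hs\in\mathcal H(\sigma)$. This proves:
\begin{itemize}
\item[$(\dagger)$] If $P$ is a separator and a component $E$ of $\Sigma-P$ contains a vertex of $Z-\nbhd_R(P)$, then $Z\subset\nbhd_R(E)$.
\end{itemize}

Call a hyperplane of $\Sigma$ \emph{deep} if, on each side of it, $Z$ has a vertex at distance greater than $R$ from its carrier. Let $v$ be the label of a deep hyperplane. If $v$ is a satellite, then one side of the carrier is a separator $P$. Each component of $\Sigma-P$ lies on one side of the hyperplane, so $(\dagger)$ gives a contradiction. Hence $v$ is axial, and the hyperplane crosses an axis $\ell$. The separator $\Par(\ell)$ contains the carrier, so the same reasoning shows $Z\subset\nbhd_R(\Par(\ell))$.

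Only finitely many axes satisfy this inclusion. Let $\ell_1,\dots,\ell_k$ be those among them to which $Z$ has unbounded projection. For $i\neq j$ the projection of $\Par(\ell_i)$ to $\ell_j$ is unbounded, so $\Par(\ell_i)$ contains a parallel copy of $\ell_j$. Hence the types of the $\ell_i$ are pairwise adjacent and their parallel sets pairwise intersect. A common vertex of the parallel sets lies in a standard flat $F$ whose axes are $\ell_1,\dots,\ell_k$.

A hyperplane that separates two vertices of $Z$ and is not deep has its carrier within $R$ of one of them. Only finitely many deep hyperplanes miss $F$. Thus there is a bound on the number of hyperplanes that miss $F$ and separate two given vertices of $Z$. It follows that $Z\ceq\pi_F(Z)$, which is a product of $k$ unbounded intervals. By Lemma~\ref{lem:cocompact} this product is quasiisometric to the group $G_\sigma$, so its asymptotic cones are homogeneous. Therefore none of the intervals is a ray. So $\pi_F(Z)=F$, and by (C2) the set $Z$ contains a parallel copy $F_\sigma$ of $F$.

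There are finitely many orbits of cubes, so $Z_\sigma$ is quasiisometric to $\RR^k$ with uniform constants. The inclusion of the $k$--flat $F_\sigma$ is therefore uniformly coarsely surjective.

It remains to show that the type of $F_\sigma$ is closed. Let $\ell\subset F_\sigma$ be a standard line of type $v$, let $w\in\zeta(v)-\{v\}$, and let $F'\supset\ell$ be the standard flat of type $\{v,w\}$. It suffices to prove that $F'\subset\hs^+$ for all $\hs\in\mathcal H(\sigma)$.

Let $B$ and $\hat B$ belong to the wall of $\hs$. The projection $\pi_{F'}(B)$ cannot have type $\{v\}$. Indeed, suppose its type contains $v$. The type of $B$ is closed, so it contains $w$. The labels on a shortest path from $F'$ to $B$ lie in $\lk(v)\subset\st(w)$, and $w$ is not among them, since it could be commuted to the start of the path. By (C3), the type of $\pi_{F'}(B)$ contains $w$.

The convex set $\hat B\cap F'$ is empty or coarsely equivalent to $\pi_{F'}(B)$. So it is empty, a finite rectangle, a strip in the $w$--direction, or all of $F'$. In each case every component of $F'-\hat B$ meets $\ell$. As $\ell\subset\hs^+$, we get $F'\subset\hs^+$.
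\end{proof}

\subsection{Hyperbolicity}
\begin{lemma}\label{lem:fewwalls}
If $x$ and $x'$ lie on a standard line $\ell$ of axial type, then the number of walls separating $\psi(x)$ from $\psi(x')$ is uniformly bounded.
\end{lemma}
\begin{proof}
Let $C\subset G-\nbhd_r(K)$ be a good component containing exactly one of the two points, say $\psi(x)$. Let $P$ be admissible and $D$--close to $\phi(K)$. There is a vertex $z$ of the segment $[x,x']$ with $\psi(z)$ uniformly near $\partial C$, so $z$ is uniformly near $P$. It is enough to show that $\partial C$ comes uniformly near $\psi(x)$ or $\psi(x')$.

If $\pi_\ell(P)=\ell$ then $d(x,P)=d(z,P)$. So $\psi(x)$ is uniformly near $K$, and hence uniformly near $\partial C$.

Otherwise, take the 2--flat $F$ from Lemma~\ref{lem:detour}. By (C2), the vertices of $F$ in any given uniform neighborhood of $P$ lie in a uniform ball about $z$. If $x$ and $x'$ were both far from $z$, we could join them by a path in $F$ that stays far from $P$. Applying $\psi$ would put $\psi(x')$ in $C$. So one of them is uniformly near $z$.
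\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:complex}]
By Dilworth's theorem, a grid of size $m$ in $Y$ yields chains of halfspaces $\hs_1\subsetneq\dots\subsetneq\hs_k$ and $\mathfrak k_1\subsetneq\dots\subsetneq\mathfrak k_k$, with $k\geq m/\dim Y$, such that every wall of the first chain crosses every wall of the second. Choose vertices
\[x_1\in\hs_1^+\cap\mathfrak k_1^+,\quad x_2\in(G-\hs_k)^+\cap\mathfrak k_1^+,\quad x_3\in(G-\hs_k)^+\cap(G-\mathfrak k_k)^+,\quad x_4\in\hs_1^+\cap(G-\mathfrak k_k)^+\]
so that the perimeter of the quadrilateral $x_1x_2x_3x_4$ is minimal. By convexity we could replace any $x_i$ by the median of itself and its two neighbors. So no hyperplane separates $x_i$ from both of its neighbors. Consequently, every hyperplane separating $x_1$ from $x_2$ crosses every hyperplane separating $x_1$ from $x_4$.

By Lemma~\ref{lem:joins}, the labels of one of these two families form a clique of axial vertices. By symmetry, say it is the first. Then $x_1$ and $x_2$ are joined by at most $|\Delta|$ segments of standard lines of axial type. By Lemma~\ref{lem:fewwalls}, uniformly few walls separate $\psi(x_1)$ from $\psi(x_2)$. These points are within $D_1$ of $\hs_1$ and $G-\hs_k$, respectively, so $k$ is uniformly bounded.
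\end{proof}

\section{Coordinates on the stabilizers}\label{sec:centers}
A quasiisometry can shear a standard line of type $v$ in the direction of any $w\in\zeta(v)$, so $G$ need not act on the set of axes. In this section we construct a replacement.

\subsection{Flat subgroups}
A subgroup $H<G$ is \emph{flat} if there is a constant $D_H$ such that every $\phi(gH)$ is $D_H$--close to a standard flat. Its \emph{support} $\supp(H)$ is the set of parallelism classes of standard lines in the flat for $g=1$. A flat subgroup is undistorted and virtually Abelian of rank $|\supp(H)|$. Flatness passes to conjugates and to commensurable subgroups. By Proposition~\ref{prop:complex}, cube stabilizers are flat. We write $\supp(\sigma):=\supp(G_\sigma)$.

\begin{lemma}\label{lem:flat}
Let $H$ and $H'$ be flat.
\begin{enumerate}
\item $H\cap H'$ is flat, with support $\supp(H)\cap\supp(H')$. In particular, $H$ is virtually contained in $H'$ if and only if $\supp(H)\subset\supp(H')$.
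\item If $H$ and $H'$ lie in an Abelian flat subgroup, then $HH'$ is flat, with support $\supp(H)\cup\supp(H')$.\label{item:sum}
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof all bounds are independent of $g$.

(1) The flats for $gH$ and $gH'$ both pass near $\phi(g)$. By (C2) and the coarse intersection property of subgroups, the projection of one to the other is close to $\phi(g(H\cap H'))$.

(2) Let $F$ be the flat for the $g$--coset of the Abelian subgroup. Each $\phi(ghH')$ with $h\in H$ is close to a coordinate subflat of $F$. These subflats are parallel, because the cosets $ghH'$ are coarsely equivalent. They pass near all points of the coordinate subflat that is close to $\phi(gH)$, and each of them comes near that subflat. So their union is close to the subflat spanned by both sets of directions.
\end{proof}

For an axis $\ell$ represented by $g\Sigma_{\{v\}}$, let $c(\ell)$ be the set of parallelism classes of standard lines in $g\Sigma_{\zeta(v)}$. If $\ell\in\supp(\sigma)$ then $c(\ell)\subset\supp(\sigma)$, since the type of $F_\sigma$ is closed. In this situation we call $c(\ell)$ a \emph{center}. If $\ell'\in c(\ell)$ then $c(\ell')\subset c(\ell)$, with equality exactly when the types of $\ell$ and $\ell'$ have the same star.

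Let $I(\sigma)$ be the set of centers contained in $\supp(\sigma)$. For a center $a$, put $a^\circ:=\{\ell\in a\mid c(\ell)=a\}$. Then $a-a^\circ$ is the union of the centers properly contained in $a$, and the sets $a^\circ$ for $a\in I(\sigma)$ partition $\supp(\sigma)$.

\begin{lemma}\label{lem:centers}
Every center is the support of a finite intersection of cube stabilizers. The commensurability classes of these subgroups are permuted by conjugation, so $G$ acts on the set of centers, preserving inclusion. The stabilizer $G_a$ of a center $a=c(\ell)$ is finitely generated and satisfies $\phi(G_a)\ceq\Par(\ell)$.
\end{lemma}
\begin{proof}
Let $\ell\in\supp(\sigma)$ have type $v$, and let $B\supset\ell$ be the standard flat of type $\zeta(v)$. It is compliant, and $\Par(B)=\Par(\ell)$. For every $g\in G_B$, a bounded neighborhood of $F_{g\sigma}$ contains $B$, so $c(\ell)\subset\supp(g\sigma)$.

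Suppose $\ell'\in\supp(\sigma)-c(\ell)$ has type $u$. There is $x\in\lk(v)-\st(u)$. Moving in the $x$--direction gives vertices of $\Par(\ell)$ arbitrarily far from $\Par(\ell')$. By Lemma~\ref{lem:stabilizer}, there are $g\in G_B$ with $\phi(g)$ arbitrarily far from $\Par(\ell')$. The flat $F_{g\sigma}$ passes at bounded distance from $\phi(g)$, and a standard flat that contains a parallel copy of $\ell'$ lies in $\Par(\ell')$. So $\ell'\notin\supp(g\sigma)$ for a suitable $g$. Intersecting finitely many such $G_{g\sigma}$ with $G_\sigma$ gives a subgroup with support $c(\ell)$. Its commensurator is $G_B$.

Consider the commensurability classes of all finite intersections of cube stabilizers. Each is determined by its support, which is a union of centers. The centers are exactly those supports that are not unions of smaller ones. By Lemma~\ref{lem:flat}\eqref{item:sum}, they correspond to the classes that are not virtually generated by smaller classes. This description is invariant under conjugation.
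\end{proof}

\subsection{Monodromy}
For a center $a$, choose a free Abelian subgroup $H_a$ in the corresponding commensurability class, and put $V_a:=H_a\otimes\QQ$. The vector space does not depend on the choice. Define $V_\sigma$ from $G_\sigma$ in the same way. The \emph{monodromy} of $a$ is the image of $G_a$ in $\mathrm{GL}(V_a)$.

The \emph{stable length} $\|g\|:=\lim_k|g^k|/k$ is invariant under conjugation. On a finitely generated Abelian subgroup $H$ it extends to a seminorm on $H\otimes\RR$, which is a norm if $H$ is undistorted.

\begin{lemma}\label{lem:monodromy}
If $\Delta$ satisfies $(*)$, or if $G$ satisfies Theorem~\ref{thm:groups}\eqref{item:nolm}, then every center has finite monodromy.
\end{lemma}
\begin{proof}
Under the second hypothesis the monodromy is a finitely generated linear torsion group, so it is finite.

Assume $(*)$, and let $a=c(\ell)$ with $\ell$ of type $v$. If $\st(v)$ is a clique then $\st(v)=\zeta(v)$, so $H_a$ has finite index in $G_a$ and we are done. Otherwise no vertex of $\zeta(v)$ has a clique as its star, so $|b^\circ|=1$ for every center $b\subset a$. List these centers in an order compatible with inclusion. By Lemma~\ref{lem:flat}\eqref{item:sum}, the partial sums of the $V_b$ form a complete flag in $V_a$. A finite-index subgroup of $G_a$ preserves this flag. It also preserves the stable length, and a bounded group of real triangular matrices is finite.
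\end{proof}

\begin{proposition}\label{prop:coordinates}
Suppose every center has finite monodromy. Then there are free Abelian subgroups $\Lambda_a<G$, indexed by the centers, with $g\Lambda_ag^{-1}=\Lambda_{ga}$, such that for every cube $\sigma$:
\begin{enumerate}
\item The $\Lambda_a$ with $a\in I(\sigma)$ generate their direct sum $\Lambda_\sigma$. This is a finite-index normal subgroup of $G_\sigma$ that fixes $\sigma$ pointwise.
\item If $\tau$ is a face of $\sigma$ then $\Lambda_\tau\cap G_\sigma=\Lambda_\sigma$.\label{item:faces}
\item If $J\subset I(\sigma)$ is closed under passing to smaller centers, then $\bigoplus_{b\in J}\Lambda_b$ is flat, with support $\bigcup J$.\label{item:partial}
\end{enumerate}
\end{proposition}
\begin{proof}
Take one center $a$ from each orbit. The subspace $\sum_{b\subsetneq a}V_b$ of $V_a$ is $G_a$--invariant and has codimension $|a^\circ|$. Since the monodromy is finite, it has an invariant complement $U_a$.

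The kernel of $G_a\to\mathrm{GL}(V_a)$ is finitely generated, so it centralizes a finite-index subgroup of $H_a$. Intersecting the finitely many $G_a$--conjugates of that subgroup, we may assume that $H_a$ is normal in $G_a$. Put $\Lambda_a:=H_a\cap U_a$, and extend equivariantly.

There are finitely many orbits of cubes. So, after replacing every $\Lambda_a$ by its subgroup of $k$--th powers for a single $k$, the $\Lambda_a$ with $a\in I(\sigma)$ lie in a free Abelian finite-index subgroup of $G_\sigma$ that fixes $\sigma$ pointwise.

For $J$ as in \eqref{item:partial}, induction gives $\sum_{b\in J}U_b=\sum_{b\in J}V_b$. By Lemma~\ref{lem:flat}\eqref{item:sum} this space has dimension $|\bigcup J|=\sum_{b\in J}|b^\circ|$, so the first sum is direct. This proves \eqref{item:partial}, and the case $J=I(\sigma)$ proves (1).

If $\tau$ is a face of $\sigma$ then $I(\sigma)\subset I(\tau)$, so $\Lambda_\sigma$ is a direct summand of $\Lambda_\tau$. Every element of $\Lambda_\tau\cap G_\sigma$ has a positive power in this summand, so it lies in the summand.
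\end{proof}

Let $Y_a$ be the set of vertices $y$ of $Y$ with $a\in I(y)$. These are the vertices fixed by some finite-index subgroup of $H_a$. Intervals in $Y$ are finite, so $Y_a$ is convex. An edge $e$ has $a\in I(e)$ exactly when both of its endpoints are in $Y_a$. The group $\Lambda_a$ fixes $Y_a$ pointwise. Finally, $\Lambda_\sigma$ is Abelian and virtually contains $H_a$ for all $a\in I(\sigma)$, so it fixes each of these centers and preserves each of the sets $Y_a$.

\section{Establishing residual finiteness}\label{sec:positive}
In this section we assume that every center has finite monodromy, and fix subgroups as in Proposition~\ref{prop:coordinates}. We write each $\Lambda_\sigma$ additively. Given $n\geq1$, put $N_\sigma:=n\Lambda_\sigma$, and let $N$ be the normal subgroup of $G$ generated by all of the $N_\sigma$. Let $q\colon Y\to\bar Y:=N\backslash Y$ be the quotient map.

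\subsection{The quotient is CAT(0)}
The vertices of the link $\Lk(\sigma)$ are the cubes $e$ that have $\sigma$ as a codimension one face. The group $\Lambda_\sigma$ acts on the link with finitely many orbits of simplices, and the stabilizer of $e$ is $\Lambda_e$.

Choose a representative of each $\Lambda_\sigma$--orbit of vertices. If $e=\lambda e_0$, with $e_0$ a representative, and $a\in I(\sigma)-I(e)$, let $h_a(e)$ be the $\Lambda_a$--component of $\lambda$. A vertex is specified by its orbit and by arbitrary values of these \emph{coordinates}. The \emph{difference} of two vertices is:
\[\delta(e,e'):=\big(h_a(e')-h_a(e)\big)_{a\in I(\sigma)-(I(e)\cup I(e'))}\]
The $\Lambda_\sigma$--orbit of the pair $(e,e')$ is determined by the orbits of $e$ and $e'$ and by $\delta(e,e')$. In particular, these data determine whether $e$ and $e'$ are adjacent.

Choose a basis for each $\Lambda_a$ with $a\in I(\sigma)$, and use the supremum norm. Make all of these choices for one $\sigma$ in each $G$--orbit, and transport them to the other cubes by arbitrarily chosen elements of $G$. There is then a uniform $c\geq1$ such that $|\delta(e,e')|\leq c$ for all adjacent pairs.

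\begin{lemma}\label{lem:links}
If $n>3c$ then $N_\sigma\backslash\Lk(\sigma)$ is a flag simplicial complex. The images of $e$ and $e'$ are adjacent if and only if $\delta(e,e')$ is congruent modulo $n$ to the difference of an adjacent pair from the same two $\Lambda_\sigma$--orbits. Any given finite full subcomplex of $\Lk(\sigma)$ embeds as a full subcomplex of the quotient for all large $n$.
\end{lemma}
\begin{proof}
Passing to the quotient reduces all coordinates modulo $n$, which gives the adjacency criterion. Adjacent vertices have distinct images, since otherwise their difference would be $0$ and they would be equal.

Consider a set of pairwise adjacent vertices of the quotient, and fix $a$. The residues of those $a$--coordinates that are defined pairwise differ by vectors of norm at most $c$. As $n>3c$, they lift to elements of $\Lambda_a$ that pairwise differ by exactly those vectors, and the lifts are unique up to a common translation by $n\Lambda_a$. Doing this for every $a$ lifts the set to a set of pairwise adjacent vertices, uniquely up to $N_\sigma$. Since $\Lk(\sigma)$ is flag, the original set spans exactly one simplex.

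The last statement holds once $n$ exceeds $c$ plus the norm of every difference that occurs in the finite subcomplex.
\end{proof}

\begin{proposition}\label{prop:quotient}
If $n>3c$ then $\bar Y$ is a CAT(0) cube complex, $N\cap G_\sigma=N_\sigma$, and the link of $q(\sigma)$ is $N_\sigma\backslash\Lk(\sigma)$. The group $G/N$ acts geometrically on $\bar Y$. Each nontrivial $g\in G$ lies outside $N$ for all large $n$.
\end{proposition}
\begin{proof}
Consider the complex of groups for the action of $G$ on the barycentric subdivision of $Y$ \cite[Chapter~III.$\mathcal C$]{BH99}. A simplex $s=(\sigma_0\subset\dots\subset\sigma_k)$ has stabilizer $G_s=\bigcap_iG_{\sigma_i}$, which contains $N_s:=N_{\sigma_k}$ as a finite-index normal subgroup. If $s'$ is a face of $s$ then $N_{s'}\cap G_s=N_s$, by Proposition~\ref{prop:coordinates}\eqref{item:faces}. The groups $G_s/N_s$ therefore form a complex of finite groups, and its fundamental group is $G/N$.

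Near a point coming from the interior of a cube $\sigma$, the local development of this complex of groups is isometric to an open subset of the product of $\sigma$ with the cone on $N_\sigma\backslash\Lk(\sigma)$. By Lemma~\ref{lem:links} and Gromov's link condition, it is nonpositively curved. A nonpositively curved complex of groups is developable, and its simply connected development is CAT(0) \cite[Theorem~III.$\mathcal C$.4.17]{BH99}. Developability says that $N\cap G_s=N_s$, and the development is $N\backslash Y$. This proves all but the last statement.

Let $y$ be a vertex of $Y$. If $gy=y$ then $g\notin N$ as soon as $g\notin n\Lambda_y$. Otherwise, the convex hull of $\{y,gy\}$ is a finite subcomplex. By Lemma~\ref{lem:links}, the restriction of $q$ to it is a local isometry for large $n$. A local isometry between CAT(0) cube complexes is injective, so $q(y)\neq q(gy)$.
\end{proof}

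\subsection{The quotient is hyperbolic}
We will lift grids from $\bar Y$ to $Y$. The map $q$ is branched along the sets $Y_a$, so a loop around the image of $Y_a$ could lift to a path whose ends differ by an element of $n\Lambda_a$. The next lemma will rule this out for short loops.

\begin{lemma}\label{lem:holonomy}
For every $m$ there is $\kappa(m)$ with the following property. Let $e$ and $e'$ be edges at a vertex $y$ of $Y$, and let $a\in I(y)$. Suppose their other endpoints are joined by an edge path of length at most $m$ that is disjoint from $Y_a$. Then $|h_a(e')-h_a(e)|\leq\kappa(m)$.
\end{lemma}
\begin{proof}
We may assume that $y$ is one of the finitely many vertices at which coordinates were chosen. Write $e=\lambda e_0$ and $e'=\lambda'e_0'$, where $\lambda,\lambda'\in\Lambda_y$ and $e_0,e_0'$ are representatives. By Proposition~\ref{prop:complex}\ref{item:orbit}, the points $\phi(\lambda)$ and $\phi(\lambda')$ are uniformly near $Z_e$ and $Z_{e'}$, respectively, and so are uniformly near $F_y$.

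Let $\mathcal L$ be the set of $\ell\in\supp(y)$ with $a\subset c(\ell)$. If $z$ is a vertex of the path and $\ell\in\mathcal L$, then $\ell\notin\supp(z)$, because $a\notin I(z)$. Thus $\pi_\ell(F_z)$ is a point, and $\pi_\ell(Z_z)$ has uniformly bounded diameter. The sets $Z_z$ for consecutive vertices of the path intersect, the first contains $Z_e$, and the last contains $Z_{e'}$. So for every $\ell\in\mathcal L$, the distance between $\pi_\ell(\phi(\lambda))$ and $\pi_\ell(\phi(\lambda'))$ is bounded in terms of $m$.

Let $J:=\{b\in I(y)\mid a\not\subset b\}$ and $\Lambda':=\bigoplus_{b\in J}\Lambda_b$. By Proposition~\ref{prop:coordinates}\eqref{item:partial}, $\Lambda'$ is flat with support $\supp(y)-\mathcal L$. Hence $\phi(\lambda+\Lambda')$ is uniformly close to a coordinate subflat of $F_y$ in these directions. By the previous paragraph, the distance from $\phi(\lambda')$ to that subflat is bounded in terms of $m$. So $\lambda'-\lambda$ belongs to one of finitely many cosets of $\Lambda'$, depending only on $m$. Since $a\notin J$, its $\Lambda_a$--component is bounded.
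\end{proof}

\begin{proposition}\label{prop:grids}
If $n>\kappa(4m)+3c$ then every grid of size $m$ in $\bar Y$ lifts to a grid in $Y$.
\end{proposition}
\begin{proof}
We lift one square at a time, taking the rows from bottom to top and each row from left to right. Suppose $\gamma\colon\Omega\to Y$ is a lift of the union $\Omega$ of the squares that precede $[i,i+1]\times[j,j+1]$. The 1--skeleton of $\Omega$ is isometrically embedded in that of $[0,m]^2$, and $q$ does not increase distances. So $\gamma$ is an isometric embedding of 1--skeleta.

If $i=0$ or $j=0$ then the next square meets $\Omega$ in at most one edge. Some $N$--translate of any lift of the square then extends $\gamma$.

Otherwise, let $y:=\gamma(i,j)$, and let $e$ and $e'$ be the edges from $y$ to $\gamma(i+1,j)$ and $\gamma(i,j+1)$. Their images are adjacent in the link of $q(y)$. By Lemma~\ref{lem:links}, their difference $(\delta_a)$ is congruent modulo $n$ to the difference $(d_a)$ of an adjacent pair from the same orbits. Here $a$ ranges over $I(y)-(I(e)\cup I(e'))$ and $|d_a|\leq c$. We will arrange that $\delta_a=d_a$ for all $a$. Then $e$ and $e'$ span a square, which is the required lift because the links of $\bar Y$ are simplicial.

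Fix $a$. Since $Y_a$ is convex, $\gamma^{-1}(Y_a)$ contains every geodesic of $\Omega$ between two of its vertices. It contains $(i,j)$, but neither $(i+1,j)$ nor $(i,j+1)$. It is therefore the vertex set of a rectangle $[i_0,i]\times[j_0,j]$. There are three cases.

\emph{Case 1: $i_0=0$.} The part $[0,i]\times[j,j+1]$ of $\Omega$ meets the rest along $[0,i]\times\{j\}$, whose image is fixed by $\Lambda_a$. On this part we may compose $\gamma$ with any element of $n\Lambda_a$ and still have a lift. Choose the element that makes $\delta_a=d_a$. This does not change $\delta_b$ for $b\neq a$. It does not change any $\gamma^{-1}(Y_b)$ with $b\in I(y)$, since $\Lambda_y$ preserves $Y_b$.

\emph{Case 2: $j_0=0$.} Do the same with the part $[i,m]\times[0,j]$, which meets the rest of $\Omega$ along $\{i\}\times[0,j]$.

\emph{Case 3: $i_0>0$ and $j_0>0$.} Treat these $a$ last. The boundary of the rectangle $[i_0-1,i+1]\times[j_0-1,j+1]$, with the corner $(i+1,j+1)$ deleted, is a path in $\Omega$ from $(i,j+1)$ to $(i+1,j)$. It has length at most $4m$, and its image avoids $Y_a$. By Lemma~\ref{lem:holonomy}, $|\delta_a-d_a|\leq\kappa(4m)+c<n$. Thus $\delta_a=d_a$ already.
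\end{proof}

\begin{proof}[Proof of the positive results]
Suppose that $\Delta$ satisfies $(*)$ or that $G$ satisfies Theorem~\ref{thm:groups}\eqref{item:nolm}. By Lemma~\ref{lem:monodromy}, the constructions of this section apply. By Propositions~\ref{prop:complex} and~\ref{prop:grids}, for all large $n$ the complex $\bar Y$ contains no grid of size $m_0$. A CAT(0) cube complex with a bound on the size of its grids is hyperbolic \cite[Section~3]{Gen19}. Proposition~\ref{prop:quotient} now gives Theorem~\ref{thm:groups}\eqref{item:rh}.

Agol's theorem \cite{Ago13} says that a hyperbolic group acting geometrically on a CAT(0) cube complex has a finite-index subgroup that acts freely with special quotient. Such a subgroup embeds in a RAAG \cite{HW08}, so the hyperbolic group is residually finite. Thus \eqref{item:rh} implies \eqref{item:rf}. We have proved \eqref{item:nolm}$\implies$\eqref{item:rh}$\implies$\eqref{item:rf} in Theorem~\ref{thm:groups}, and the `if' direction of Theorem~\ref{thm:graphs}.

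For Corollary~\ref{cor:special}, fix a large $n$, and let $G_0<G$ be the preimage of a finite-index subgroup of $G/N$ that acts freely on $\bar Y$ with special quotient. That quotient is $G_0\backslash Y$, and the stabilizer of $\sigma$ in $G_0$ is the free Abelian group $N_\sigma$. A finite subgroup of $G_0$ stabilizes a cube, so it is trivial.
\end{proof}

\section{Obstructions to residual finiteness}\label{sec:negative}

\subsection{Rotations of Abelian subgroups}\label{sec:lm}
The argument here is in the spirit of \cite{LM21}. It uses the following theorem, in which a subgroup of $M$ is \emph{virtually normal} if it has a finite-index subgroup that is normal in $M$.

\begin{theorem}[Caprace, Kropholler, Reid, and Wilson \cite{CKRW20}]\label{thm:ckrw}
If $H$ is a commensurated subgroup of a finitely generated group $M$, then the intersection of all virtually normal subgroups of $M$ that contain $H$ is virtually normal.
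\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:groups}, \eqref{item:rf}$\implies$\eqref{item:nolm}]
We first claim that there is $\epsilon>0$ such that every infinite order element of $G$ has stable length at least $\epsilon$. On the cubical subdivision of $Y$, each element either fixes a vertex or translates a combinatorial geodesic \cite{Hag23}. In the first case it is conjugate into one of finitely many undistorted virtually Abelian subgroups. In the second case its translation length is at least $1$, and orbit maps are Lipschitz. The claim follows.

Suppose $g$ commensurates a finitely generated Abelian subgroup $H$, which we may assume is torsion-free. Put $M:=\langle H,g\rangle$. Since $M$ is residually finite, the intersection of its finite-index subgroups containing $H$ is Abelian. By Theorem~\ref{thm:ckrw}, some finite-index subgroup of $H$ has Abelian normal closure $H'$ in $M$.

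Every element of $H'$ has a positive power in $H$. So $H'$ maps to $H\otimes\RR$, and its image $L$ is a $g$--invariant spanning subgroup. Stable length is a $g$--invariant seminorm on $H\otimes\RR$ that is at least $\epsilon$ on $L-\{0\}$. Hence $L$ is a lattice. By Minkowski's theorem the open $\epsilon$--ball has finite volume, so the seminorm is a norm. A linear map preserving a lattice and a norm has finite order. Thus a positive power of $g$ acts trivially on $H\otimes\QQ$, and so centralizes a finite-index subgroup of $H$.
\end{proof}

\subsection{Squares}
The following gives the `only if' direction of Theorem~\ref{thm:graphs}. The idea of extending an irreducible lattice across an induced square is due to Huang \cite{Hua18}. We include a short version of the construction for completeness.

\begin{proposition}
If $\Delta$ has an induced square, then some finitely generated group quasiisometric to $A_\Delta$ contains an infinite simple group.
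\end{proposition}
\begin{proof}
By \cite{BM00} there is a torsion-free simple group $S$ acting geometrically on a product of two regular trees, of valences $k$ and $k'$. Being simple, it preserves the factors and their bipartitions. Let the square have diagonals $\{v_1,v_3\}$ and $\{v_2,v_4\}$. Choose finite groups $M_1,M_3$ of order $k$ and $M_2,M_4$ of order $k'$, and put $Q:=(M_1*M_3)\times(M_2*M_4)$. The squares of the product of trees can be identified with the elements of $Q$. In this way $S$ acts on the Cayley graph of $Q$ for the generators $\bigcup_iM_i$. The action is free and cofinite on vertices, and takes $M_i$--edges to $M_i$--edges.

Let $\Pi$ be the graph product over $\Delta$ with vertex group $\ZZ\times M_i$ at $v_i$ and $\ZZ$ at every other vertex. Choose biLipschitz bijections $\ZZ\times M_i\to\ZZ$ that fix the identity. Applying them to the syllables of reduced words gives a biLipschitz bijection $\Pi\to A_\Delta$. Let $X$ be the Cayley graph of $\Pi$ with respect to the $M_i$ and the generators of the copies of $\ZZ$. Let $\rho\colon\Pi\to Q$ be the retraction that kills the copies of $\ZZ$.

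Suppose $s\in S$ and $x,x'\in\Pi$ satisfy $\rho(x')=s\rho(x)$. Send each edge path from $x$ to an edge path from $x'$ as follows. A $\ZZ$--edge keeps its label. An $M_i$--edge goes to the $M_i$--edge lying over the $s$--image of its projection. The defining relations of $\Pi$ are the multiplication tables of the $M_i$ and commutators, and this rule takes each such loop to another one. It therefore defines an automorphism of $X$ covering $s$.

These automorphisms form a group that acts freely on the vertices of $X$, with finitely many orbits. This group is quasiisometric to $A_\Delta$. The automorphisms with $x,x'\in Q$ form a subgroup isomorphic to $S$.
\end{proof}

\section{Further questions}
Theorem~\ref{thm:groups} decides residual finiteness for each group quasiisometric to a square-free RAAG. When $(*)$ fails, we have not turned it into a condition on the graph.

\begin{question}
Which square-free graphs violating $(*)$ admit a quasiisometric group with a center of infinite monodromy?
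\end{question}

\begin{question}
Suppose $\Delta$ has induced squares and $G$ is quasiisometric to $A_\Delta$. If the coarse stabilizers in $G$ of the maximal standard product subcomplexes are residually finite, must $G$ be?
\end{question}

\begin{question}
Are the groups in Corollary~\ref{cor:special} linear?
\end{question}

\begin{question}
Let $W_\Gamma$ be a 2--dimensional right-angled Coxeter group of quadratic divergence that does not contain $F_2\times F_2$. If it is not RAAGedy, is it still true that every group quasiisometric to $W_\Gamma$ is residually finite?
\end{question}

\end{document}
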